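# Sharp local smoothing and circular maximal estimates for fractal measures in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to endpoints, the Sobolev regularity needed for $L^p\to L^q(\nu)$ estimates for the planar wave equation when $\nu$ is an $\alpha$-dimensional measure in space-time and $p\le q$. This proves two conjectures of Ham, Ko and Lee. In particular, the local circular maximal operator maps $L^p(\mathbb R^2)$ to $L^p(\nu)$ in the sharp range $p>4-\alpha$, for every $1<\alpha\le2$. We also prove the mixed-norm conjecture of Pang and Wang. The main step is an incidence theorem for light planks. Under a two-ends hypothesis, it also improves the exponent $3/2$ in Wolff's circle tangency bound to the sharp exponent $4/3$.

## 1. Introduction

Call a measure $\nu$ *$\alpha$-dimensional* if $\nu(B(z,r))\le r^\alpha$ for all balls. Let $\mathcal Af(x,t)$ be the mean of $f$ over the circle with centre $x\in\mathbb R^2$ and radius $t$. For $0<\alpha\le2$ put
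$$\gamma_\alpha(p,q)=\max\Big\{\frac12+\frac1p-\frac\alpha q,\ \ \frac3{2p}-\frac{(\alpha-1)_+}{2q},\ \ \frac2p-\frac12\Big\}.$$
We write $X\lessapprox Y$ if $X\le C_\varepsilon R^\varepsilon Y$ for every $\varepsilon>0$, and $B_R=B(0,R)\subset\mathbb R^3$.

### 1.1. Previous results

Ham, Ko and Lee [HKL] conjectured the sharp local smoothing estimate relative to $\alpha$-dimensional measures, and the sharp range for $\mathcal A:L^p\to L^q(\nu)$. Both conjectures are known for $\alpha\ge2$ [GWZ, HKL].

For $1\le\alpha\le2$, the critical exponent in the first conjecture is $p=q=\alpha+2$. At $\alpha=1$ this is Wolff's circular maximal theorem [W1, PYZ]. At $\alpha=2$ it follows from the theorem of Guth, Wang and Zhang [GWZ]. It was open for every $1<\alpha<2$; on the diagonal, [HKL, Theorem 1.6] requires $p\ge4$. The sharp estimate for $p=q=2$ is due to Erdoğan [E].

The second conjecture [HKL, Conjecture 1.2] predicts the diagonal range $p>4-\alpha$, which joins Wolff's theorem to Bourgain's [Bo]. It was proved in [HKL] under the extra condition $p>(6-2\alpha)/\alpha$, which is automatic when $\alpha\ge3-\sqrt3$. The range $p=q>3$ was known for all $\alpha>1$ [CDK].

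Pang and Wang [PW] conjectured the range of the mixed-norm estimates $\mathcal A:L^p\to L^q_x(\nu)L^s_t$. Extending [OO], they proved the cases $p=q=3$, $\alpha\le1$, $s<3/(1-\alpha)$ and $p=q=2$, $\alpha>1$, $s<2/(2-\alpha)$.

### 1.2. New results

**Theorem A.** *Let $0<\alpha\le2$ and $1\le p\le q\le\infty$. If $\gamma>\gamma_\alpha(p,q)$, then*
$$\|e^{it\sqrt{-\Delta}}f\|_{L^q(\nu)}\lesssim\|(1-\Delta)^{\gamma/2}f\|_{L^p(\mathbb R^2)}$$
*uniformly over $\alpha$-dimensional measures $\nu$ on $\mathbb R^2\times[1,2]$. This fails if $\gamma<\gamma_\alpha(p,q)$.*

The first conjecture of [HKL] is the part of Theorem A where the first term of $\gamma_\alpha$ is the largest. The second conjecture is the following corollary.

**Corollary B.** *Let $1<\alpha\le2$, $\frac1q\le\frac1p<\frac\alpha q$ and $\frac3p<1+\frac{\alpha-1}q$. Then $\|\mathcal Af\|_{L^q(\nu)}\lesssim\|f\|_p$ for $\alpha$-dimensional $\nu$ on $\mathbb R^2\times[1,2]$. Also $\|\sup_{1\le t\le2}|\mathcal Af|\|_{L^q(\nu)}\lesssim\|f\|_p$ for $\alpha$-dimensional $\nu$ on $\mathbb R^2$.*

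**Theorem C.** *Let $0<\alpha\le2$ and $1\le p,q,s\le\infty$. If*
$$\frac1s>\gamma_\alpha\big(p,\max(p,q)\big)-\frac12,$$
*then $\|\mathcal Af\|_{L^q_x(\nu)L^s_t[1,2]}\lesssim\|f\|_p$ for all $\alpha$-dimensional $\nu$ on the unit disc.*

With $\ge$ in place of $>$, this condition is exactly the set of necessary conditions derived in [PW, §7]. So Theorem C proves the Pang–Wang conjecture, which was stated up to boundary cases.

**Corollary D.** *Let $u$ solve the planar wave equation with $u(\cdot,0)=0$ and $u_t(\cdot,0)\in L^p_{\rm loc}$, where $2<p<\infty$. If $0<\alpha\le2$ and $0<\beta<1-\gamma_\alpha(p,p)$, then*
$$\dim_H\{x:\ u(x,\cdot)\notin C^\beta_{\rm loc}[0,\infty)\}\le\alpha .$$

For $\frac14<\beta\le\frac12$ and any $p>2$, this gives the bound $4\beta$ anticipated in [PW], in place of their $2\beta+1$.

### 1.3. The incidence theorem

Let $e_\theta=(\cos\theta,\sin\theta)$, $e_\theta^\perp=(-\sin\theta,\cos\theta)$, and
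$$\Pi_\theta(u,v)=\{y\in\mathbb R^2:\ |y\cdot e_\theta|\le u,\ |y\cdot e_\theta^\perp|\le v\}.$$
A *plank* at scale $R$ is a pair $T=(\theta,y)$, where $\theta$ is one of $\lceil100R^{1/2}\rceil$ equally spaced angles and $y\in\mathbb Ze_\theta+R^{1/2}\mathbb Ze_\theta^\perp$. Put
$$T^\eta=\{(x,t)\in B_R:\ x+te_\theta-y\in R^\eta\,\Pi_\theta(1,R^{1/2})\}.$$
This is a slightly enlarged $1\times R^{1/2}\times R$ box. It parametrizes the circles tangent to a given $1\times R^{1/2}$ rectangle.

For $R^{-1/2}\le\sigma\le1$, a *$\sigma$-envelope* is a set of planks of the form
$$U=\{(\theta,y):\ |e_\theta-e_{\theta_0}|\le\sigma,\ \ y-y_0\in\Pi_{\theta_0}(\sigma^2R,\sigma R)\}.$$

Let $\omega$ be a finite measure on $B_R$, let $W$ be a finite set of planks, and let $Y(T)\subset T^\eta$ be Borel sets with $I=\sum_{T\in W}\omega(Y(T))>0$. Define
$$\mu=\frac I{\|\omega\|},\qquad k=\frac I{\#W},\qquad D=\sup_{\sigma,U}\frac{\#(W\cap U)}{(\sigma^2R)^{3/2}}\ge1 .$$
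Thus $\mu$ is the average number of planks per point, and $k$ is the average mass per plank. We use two hypotheses.

- **Ball condition:** $\omega(B(z,r))\le r^\alpha$ for all $z$ and all $r\ge1$.
- **Two-ends condition:** $\omega(Y(T)\cap B)\le R^{-\varepsilon^2}\omega(Y(T))$ for all $T\in W$ and all cubes $B$ of a grid of side $R^{1-\varepsilon}$.

**Theorem E.** *There is an absolute constant $C$ with the following property. Given $1\le\alpha\le2$ and $0<\varepsilon<1/10$, if $\eta>0$ is small enough and $R$ is large enough, then:*

*(a) the ball condition implies $k\mu^2\le R^{C\varepsilon}R^{(\alpha+1)/2}$;*

*(b) the two-ends condition implies $\mu^4\le R^{C\varepsilon}\#W$;*

*(c) the two conditions together imply $k\mu^{\alpha+1}\le R^{C\varepsilon}D^{\alpha/2}R^{(\alpha+1)/2}$.*

Part (b) gives $\#W\le R^{C\varepsilon}(\|\omega\|/k)^{4/3}$. This is sharp for Lebesgue measure and the family of all planks meeting $B_R$. The tangency bounds in [W3, PYZ, Z] have exponent $3/2$, and better bounds were known for well-spaced circles [MO]. Our two-ends condition is stronger than Wolff's bipartite hypothesis, so (b) does not settle the discrete tangency problem.

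### 1.4. Inputs and method

Apart from standard facts, we use one theorem. Write $|E|_\delta$ for the $\delta$-covering number. A nonempty set $E$ is a $(\delta,\tau,K)$-set if $|E\cap B(x,r)|_\delta\le Kr^\tau|E|_\delta$ for all $x$ and $r\ge\delta$.

**Furstenberg set theorem** (Ren–Wang [RW], building on Orponen–Shmerkin [OS1]). *Given $0<\sigma\le1$, $0<\tau\le2$ and $\varepsilon>0$, there is $\varepsilon_0>0$ such that the following holds for small $\delta$. Let $L\subset[0,2]^2$ be a $(\delta,\tau,\delta^{-\varepsilon_0})$-set. For each $(p,q)\in L$, let $\Theta_{p,q}\subset[0,2]$ be a $(\delta,\sigma,\delta^{-\varepsilon_0})$-set. Then*
$$\big|\{(\vartheta,q+p\vartheta):(p,q)\in L,\ \vartheta\in\Theta_{p,q}\}\big|_\delta\ge\delta^{\,\varepsilon-\sigma-\min\{\tau,\,(\sigma+\tau)/2,\,1\}}.$$

We encode a sequence of incidence configurations by a submodular function of four scale exponents. At almost every scale, the Furstenberg set theorem constrains the gradient of this function (§2). We integrate these constraints using a minimum principle and a sumset inequality (§3), and deduce Theorem E (§4). Sections 5 and 6 contain the Fourier analysis.

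Several ideas come from earlier work.

- Multi-parameter limiting branching functions appear in Cohen–Pohoata–Zakharov [CPZ].
- Lemma 2.3 reflects the fact, developed much further in [OS2, CSWZ], that regular direction sets obey stronger Furstenberg estimates.
- Lemma 3.2 is modelled on Besicovitch's density inequality for sumsets [Be].
- The two-ends induction is Wolff's [W4]. It was combined with Furstenberg estimates in [WW].
- Envelopes come from [GWZ]. A related wave packet density is used in [GW].

## 2. Entropy profiles

For $z=(x,t)$ let $Q_z(\theta)=x\cdot e_\theta+t$. For each $\theta$, the jet $(Q_z'',Q_z',Q_z)(\theta)$ is a uniformly bi-Lipschitz linear function of $z$. With the right sides evaluated at $\theta$,
$$\begin{aligned}
Q(\theta+\phi)&=Q+Q'\sin\phi+Q''(1-\cos\phi),\\
Q'(\theta+\phi)&=Q'\cos\phi+Q''\sin\phi,\\
Q''(\theta+\phi)&=Q''\cos\phi-Q'\sin\phi .
\end{aligned}\tag{2.1}$$

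Let $R\to\infty$ along a sequence. For each $R$, let $(z,\theta)$ be a random point of $B_1\times[0,2\pi)$. Let $[u]_a$ denote $u$ rounded down to a multiple of $2^{-\lfloor a\log_2R\rfloor}$, and put $\theta_d=[\theta]_d$. On the convex cone
$$\Omega=\{(a,b,c,d):\ 0\le a\le b\le c,\ \ b-a\le d,\ \ c-b\le d\}$$
define the random variables
$$Z_{(a,b,c,d)}=\big([Q_z''(\theta_d)]_a,\ [Q_z'(\theta_d)]_b,\ [Q_z(\theta_d)]_c,\ \theta_d\big).$$

Write $Z\simeq Z'$ if each variable determines the other up to $O(1)$ values. By (2.1) and the definition of $\Omega$, changing $\theta$ by $O(R^{-d})$ distorts the box $\{|Q''|\le R^{-a},|Q'|\le R^{-b},|Q|\le R^{-c}\}$ by a bounded factor. Hence
$$(Z_{(a,b,c,d)},\theta_{d'})\simeq Z_{(a,b,c,d')}\quad(d'\ge d),\qquad (Z_v,Z_{v'})\simeq Z_{v\vee v'} .\tag{2.2}$$
Here $\vee$ is the coordinatewise maximum, under which $\Omega$ is closed. Also, if $v\le v'$, then $Z_v$ determines $Z_{v'}$ up to $O(R^{|v'-v|_1})$ values.

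In §§2–4, logarithms and entropies $\mathbf H$ are to base $R$. The *information* $i(Z)$ is minus the logarithm of the probability of the value taken by $Z$. We call $H:\Omega\to[0,\infty)$ the *profile* of the sequence if:

- $\mathbf H(Z_v)\to H(v)$ locally uniformly;
- $i(Z)\to H(v)$ in probability whenever $Z\simeq Z_v$.

A profile is nondecreasing and $1$-Lipschitz in the $\ell^1$ norm. By (2.2), and because conditioning reduces entropy, it has the following submodularity property.

> **(S)** If $v\le v'$, if $w\ge0$ is supported on coordinates where $v$ and $v'$ agree, and if $v,v',v+w\in\Omega$, then $H(v'+w)-H(v')\le H(v+w)-H(v)$.

**Lemma 2.1.** *After conditioning on events of probability $R^{-o(1)}$ and passing to a subsequence, a profile exists.*

*Proof.* Let finite sets $V_R$ increase slowly to a dense subset of $\Omega$. For each $v\in V_R$, discard the atoms of $Z_v$ of probability below $R^{-|v|_1-1}$, and pigeonhole the dyadic size of the probability of the atom. This gives an event of probability $R^{-o(1)}$, on which we condition.

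Conditioning multiplies the probability of an atom by at most $R^{o(1)}$. The atoms whose probability is multiplied by less than $1/\ln R$ have total conditional probability at most $1/\ln R$. So $i(Z_v)$ concentrates for $v$ in the dense set. It concentrates at its mean, since $Z_v$ takes $R^{O(1)}$ values.

Now apply the Arzelà–Ascoli argument. The inequality $\mathbb E|i(Z)-i(Z')|\le\mathbf H(Z|Z')+\mathbf H(Z'|Z)$ extends the concentration to all $v$ and all $Z\simeq Z_v$. ∎

Fix a profile $H$. Identify the triangle $\mathcal T=\{(a,c):0\le a\le c\le1\}$ with a subset of $\partial\Omega$ by setting
$$b=\frac{a+c}2,\qquad d=\frac{c-a}2 .$$
Let $h=H|_{\mathcal T}$. The side $d=0$ describes balls, the side $a=0$ describes envelopes, and the vertex $(0,1)$ describes planks. Define also
$$A(d)=H(1,1,1,d)-H(1,1,1,0),\qquad s(d)=A'(d)\in[0,1].$$
Thus $A$ is the entropy of the direction given the point.

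Since $\mathcal T$ has codimension two in $\Omega$, the next lemma needs more than Rademacher's theorem.

**Lemma 2.2.** *At almost every point of $\mathcal T$, the function $H$ is differentiable relative to $\Omega$. Its gradient $(H_a,H_b,H_c,H_d)$ lies in $[0,1]^4$, and $H_d\ge s(d)$.*

*Proof.* For almost every $a_0$, the derivative $\partial_aH(a_0,w)$ exists for all $w\in\mathbb Q^3$ with $(a_0,w)\in\operatorname{int}\Omega$. By (S) it is nonincreasing in $w$. For $v_0=(a_0,w_0)$ in the interior of $\mathcal T$, put
$$\underline e(v_0)=\sup_{w>w_0}\partial_aH(a_0,w)\ \le\ \overline e(v_0)=\inf_{w<w_0}\partial_aH(a_0,w),$$
where the inequalities between vectors are strict in every coordinate.

Along the line $a=a_0$ in $\mathcal T$, the coordinates $b,c,d$ all increase strictly. So the open intervals $(\underline e,\overline e)$ at different points of this line are disjoint, and all but countably many are empty. Hence $\underline e=\overline e=:H_a$ almost everywhere in $\mathcal T$.

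At such a point $v_0$, (S) bounds increments in $a$ near $v_0$ between the increments along two rational lines, one with $w<w_0$ and one with $w>w_0$. Therefore
$$H(v+(r,0,0,0))-H(v)=H_a\,r+o(\rho)$$
uniformly when both points lie in $\Omega\cap B(v_0,\rho)$. The same argument applies to increments in $d$, because $a,b,c$ all increase strictly along a line $d=d_0$ in $\mathcal T$.

Any $(a,b,c,d)\in\Omega$ near $v_0$ can be joined to $\mathcal T$ inside $\Omega$ in three moves. Replace $a$ by $\max(a,2b-c)$, then replace $d$ by $c-b$, and finally replace the first coordinate by $2b-c$. Differentiability now follows from Rademacher's theorem for $h$. The inequality $H_d\ge s(d)$ is (S) with $v'=(1,1,1,d)$. ∎

**Lemma 2.3.** *At an interior point $v_0$ of $\mathcal T$ where $H$ is differentiable and $H_d>0$,*
$$H_a>0\implies H_b\ge\min(1,H_a+H_d),\qquad H_b>0\implies H_c\ge\min(1,H_b+H_d).$$

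*Proof.* Let $0<\rho<d$ be small, and put $\delta=R^{-\rho}$ and $\vartheta=R^d(\theta-\theta_d)$. Evaluate $Q=Q_z$ and its derivatives at $\theta_d$.

For the first implication, set
$$(e,e')=(H_a,H_b),\quad v_1=v_0,\quad p=R^a(Q''-[Q'']_a),\quad q=R^b(Q'-[Q']_b).$$
For the second, set
$$(e,e')=(H_b,H_c),\quad v_1=v_0+(\rho,0,0,0),\quad p=R^b(Q'-[Q']_b),\quad q=R^c(Q-[Q]_c).$$
Let $\mathbf e,\mathbf e'$ be the coordinate vectors corresponding to $e,e'$, let $\mathbf d=(0,0,0,1)$, and put $Y=Z_{v_1}$.

Consider $R^bQ_z'(\theta_{d+\rho})$ in the first case and $R^cQ_z(\theta_{d+\rho})$ in the second. By (2.1), this quantity equals $q+p\vartheta+O(\delta)$ plus a function of $(Y,\theta_{d+\rho})$. In the second case we use that $Y$ determines $Q''$ to within $O(R^{-a-\rho})$. Together with (2.2), this gives for $0\le r\le\rho$
$$\begin{aligned}
(Y,[p]_r,[q]_r)&\simeq Z_{v_1+r(\mathbf e+\mathbf e')},\\
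(Y,[p]_\rho,[q]_\rho,[\vartheta]_r)&\simeq Z_{v_1+\rho(\mathbf e+\mathbf e')+r\mathbf d},\\
(Y,[\vartheta]_\rho,[q+p\vartheta]_\rho)&\simeq Z_{v_1+\rho(\mathbf e'+\mathbf d)} .
\end{aligned}$$
All these indices lie in $\Omega$. Put $\tau=e+e'$ and $\sigma=H_d$. Up to $o(\rho)$, the limiting informations of the three variables exceed that of $Y$ by
$$\tau r,\qquad\tau\rho+\sigma r,\qquad(e'+\sigma)\rho .$$

Fix a small $\varepsilon_1$ with $1/\varepsilon_1\in\mathbb N$. Let $\mathcal G$ be the event that these three values are correct to within $\varepsilon_1\rho$ for all $r\in\{0,\varepsilon_1\rho,\dots,\rho\}$. If $\rho$ is small enough, then $\mathbb P(\mathcal G)\to1$. Condition on a value of $Y$ for which $\mathcal G$ has probability at least $3/4$.

Let $L$ be the set of values of $([p]_\rho,[q]_\rho)$ given which $\mathcal G$ has probability at least $1/2$. Then $L$ has probability at least $1/2$. Each of its elements has probability $\delta^{\tau+O(\varepsilon_1)}$. Each dyadic square of side about $R^{-r}$ that meets $L$ has probability at most $R^{-\tau r}\delta^{-O(\varepsilon_1)}$. So $L$ is a $(\delta,\tau,\delta^{-O(\varepsilon_1)})$-set.

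In the same way, the values of $[\vartheta]_\rho$ that occur on $\mathcal G$ with a given element of $L$ form a $(\delta,\sigma,\delta^{-O(\varepsilon_1)})$-set. By the third information estimate, the resulting points $(\vartheta,q+p\vartheta)$ have covering number at most $\delta^{-e'-\sigma-O(\varepsilon_1)}$.

Apply the Furstenberg set theorem and let $\varepsilon_1\to0$. We obtain
$$e'\ge\min\{e+e',\ (\sigma+e+e')/2,\ 1\}.$$
Since $e>0$, this gives $e'\ge\min(1,e+\sigma)$. ∎

By (S), $H_a$ is monotone along the lines $a=\text{const}$ of $\mathcal T$. We would like $H_c$ to be monotone along the lines $c=\text{const}$. This can fail when $z$ and $\theta$ are dependent, and the next lemma corrects for that. From now on, $\partial_a$ and $\partial_c$ are distributional derivatives in the coordinates $(a,c)$ of $\mathcal T$.

**Lemma 2.4.** *Fix $0\le d_0<1/2$. On $\mathcal T\cap\{d>d_0\}$ there are measurable functions $G$ and $0\le g\le1$ with the following properties, where $s=s(d)$.*

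1. $A(d)-A(d_0)\le h-G\le d-d_0$.
2. $\partial_aG=H_a+\frac12H_b$ *and* $\partial_cG\ge g+\frac12H_b$.
3. $\partial_cH_a\le0$ *and* $\partial_ag\le0$.
4. *Almost everywhere on $\{s>0\}$,*
$$H_a>0\implies g\ge H_b\ge\min(1,H_a+s),\qquad g<1\implies H_a\le H_b\le(g-s)_+ .$$

*Proof.* Define
$$G(a,c)=h(a,c)-\int_{d_0}^dH_d(c-2r,c-r,c,r)\,dr .$$
Property 1 follows from $s\le H_d\le1$.

Suppose first that $H$ is smooth. By (S), its mixed second derivatives are nonpositive. Direct differentiation gives $\partial_aG=H_a+\frac12H_b$ and $\partial_cH_a\le0$, and also
$$\mathfrak g:=\partial_cG-\tfrac12H_b=H_c-\int_{d_0}^d(H_{ad}+H_{bd}+H_{cd})(c-2r,c-r,c,r)\,dr\ \ge H_c,$$
$$\partial_a\mathfrak g=H_{ac}+\tfrac12(H_{bc}+H_{ad}+H_{bd})\le0 .$$
In the last line the two terms containing $H_{cd}$ have cancelled.

In general, apply this computation to $H^\epsilon(v)=\int H(v+\epsilon w)\varphi(w)\,dw$, where $\varphi$ is a smooth probability density compactly supported in $\operatorname{int}\Omega$. By Lemma 2.2, $\nabla H^\epsilon\to\nabla H$ boundedly and almost everywhere on $\mathcal T$. So the relations $\partial_aG=H_a+\frac12H_b$, $\partial_cH_a\le0$, $\mathfrak g\ge H_c$ and $\partial_a\mathfrak g\le0$ hold as distributions.

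Thus $\mathfrak g$ is a positive measure that decreases under translation in $a$. Its absolutely continuous part has the same monotonicity. Let $g$ be the minimum of $1$ and the density of that part. Then properties 2 and 3 hold, and $g\ge H_c$. Property 4 follows from Lemma 2.3. ∎

By Fubini's theorem, properties 2 and 3 can be integrated along almost every line in a fixed direction, between almost every pair of its points. We choose lines and points outside the exceptional null sets without further comment.

## 3. Inequalities for profiles

Fix $1\le\alpha\le2$. Define the Lipschitz function
$$M(d)=\min_{d\le b\le1-d}\big(h(b-d,b+d)-\alpha b\big),$$
and let $d_*=\max\{d\le1/2:A(d)=0\}$.

**Proposition 3.1.** *For $d_*\le d\le1/2$ we have $M(d)\ge M(0)-d_*+2A(d)$.*

*Proof.* **Step 1: $M'\ge2s$ almost everywhere on $\{s>0\}$.**

Let $d_0$ be a Lebesgue point of $s$ with $s_0=s(d_0)>0$. Take $G$ and $g$ from Lemma 2.4. For a typical $b$, let $F(u)$ be the value of $G-\alpha b-M(d_0)$ at the point with coordinates $b$ and $d=d_0+u$. Then $F(0+)\ge0$ and $F'\ge g-H_a$.

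Suppose that $g<1$ at this point. Follow the line $c=\text{const}$ to the base $d=d_0$. Along it, $a$ increases by $2u$, $b$ increases by $u$, and $g$ does not increase. Properties 1, 2 and 4 give
$$F(u)\ge u\big(\alpha-3(g-s_0)_+\big)-o(u).\tag{3.1}$$

Suppose that $H_a>0$ at the point. Follow the line $a=\text{const}$ to the base. Along it, $c$ decreases by $2u$, $b$ decreases by $u$, and $H_a$ does not decrease. Hence
$$F(u)\ge u\big(3\min(1,H_a+s_0)-\alpha\big)-o(u).\tag{3.2}$$
Both errors are $O\big(s_0^{-1}\int_{d_0}^{d_0+u}|s-s_0|\big)$, so they are uniform in $b$.

Fix $\epsilon>0$, and restrict to $u$ so small that the errors are at most $\epsilon u$. Suppose that $F(u)<(s_0-\epsilon)u$. Since $\alpha-s_0\ge0$ and $\alpha+s_0\le3$, inequalities (3.1) and (3.2) force
$$g\ge\min\Big(1,\frac{\alpha+2s_0}3\Big),\qquad H_a\le\frac{(\alpha-2s_0)_+}3 .$$
Consequently
$$g-H_a\ge\min\Big\{1,\ \frac{\alpha+2s_0}3,\ \frac{3-\alpha+2s_0}3,\ \frac{4s_0}3\Big\}\ge s_0 .$$

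The function $F(u)-(s_0-\epsilon)u$ therefore starts nonnegative, has no downward jumps, and is increasing on every interval where it is negative. So it is nonnegative. By property 1 and continuity of $h$,
$$M(d_0+u)-M(d_0)\ge(s_0-\epsilon)u+A(d_0+u)-A(d_0).$$
This proves Step 1.

**Step 2: for almost every $d_0$ with $s(d_0)>0$, we have $M(d)\ge M(d_0)$ for all $d>d_0$.**

By Lemma 2.3 we may assume that $H_a\le H_b\le H_c$ at almost every point $v_r=(r-d_0,r,r+d_0,d_0)$. Put $\beta(r)=H(v_r)$. Then $H_a\le\frac13\beta'$ and $H_a+H_b\le\frac23\beta'$ at these points.

Let $u=d-d_0$. Starting at $(b-d,b,b+d,d)$, follow the two segments
$$(r-d_0,\,b,\,b+d,\,d),\quad b-u\le r\le b,\qquad\text{and}\qquad(r-d_0,\,r,\,b+d,\,d),\quad b\le r\le b+u .$$
They lie in $\Omega$. The point with parameter $r$ dominates $v_r$ and agrees with it in the moving coordinates. By (S) and monotonicity,
$$\beta(b+u)\le h(b-d,b+d)+\tfrac13\big(\beta(b)-\beta(b-u)\big)+\tfrac23\big(\beta(b+u)-\beta(b)\big).$$
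Hence
$$h(b-d,b+d)\ge\tfrac13\big(\beta(b-u)+\beta(b)+\beta(b+u)\big)\ge M(d_0)+\alpha b .$$

**Step 3: conclusion.**

Monotonicity and the Lipschitz bound give $h(b-d,b+d)\ge h(b,b)-d$. So $M(d_*)\ge M(0)-d_*$.

For $d>d_*$, put $\widetilde M(r)=\min_{[r,d]}M$. This function is Lipschitz and nondecreasing. By Step 2 it equals $M$ almost everywhere on $\{s>0\}$. By continuity it also equals $M$ at $d_*$. Step 1 now gives $\widetilde M'\ge2s$ almost everywhere. Integrate from $d_*$ to $d$. ∎

The next lemma is the sumset inequality.

**Lemma 3.2.** *Let $\phi,\psi,\zeta:[0,L]\to[0,1]$ be measurable, and let $0\le\kappa<1$. Assume that:*

- *$\int_0^u\zeta\le\kappa u$ for all $u$;*
- *$\psi(c)\le\zeta(c)$ and $\phi(a)\le\zeta(L-a)$ almost everywhere;*
- *$\zeta(c-a)\ge\min(1,\phi(a)+\psi(c))$ for almost all $a<c$ with $\phi(a)>0$ and $\psi(c)>0$.*

*Then $\int_0^L(\phi+\psi)\le\kappa L$.*

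*Proof.* Let $P=\{0\}\cup\operatorname{ess\,supp}\phi$, $Q=\{L\}\cup\operatorname{ess\,supp}\psi$ and $Q_0=Q\cup\{0\}$. By the hypotheses and continuity of translation in $L^1$,
$$\psi\le\zeta(\cdot-p)\ \text{ a.e. on }(p,L)\quad(p\in P),\qquad\phi\le\zeta(c-\cdot)\ \text{ a.e. on }(0,c)\quad(c\in Q).\tag{3.3}$$
Put $f(v)=\int_0^v(\phi+\psi)-\kappa v$.

We first show that $f'\le0$ almost everywhere on $P\cap Q$. Let $v\in P\cap Q\cap(0,L)$ be a Lebesgue point of $\phi$ and $\psi$. By (3.3), $\phi(v)\le\kappa$ and $\psi(v)\le\kappa$. If both are positive, average the third hypothesis over $0<a-v<\epsilon$ and $0<c-a<\epsilon$, and let $\epsilon\to0$. This gives $\min(1,\phi(v)+\psi(v))\le\kappa$. Since $\kappa<1$, the claim follows.

Call $c\in Q\setminus\{0\}$ a *record* if $f(c)>f(a)$ for all $a\in Q_0\cap[0,c)$. We claim that a record lies in $P$ and is a limit from the left of points of $Q$.

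Suppose not, and let $p=\max(P\cap[0,c])$. If $p<c$, put $a=\max(Q_0\cap[0,p])$. If $p=c$, put $a=\max(Q_0\cap[0,c))$. In both cases $a<c$, $\psi=0$ a.e. on $(a,p)$, and $\phi=0$ a.e. on $(p,c)$. By (3.3),
$$\int_a^c(\phi+\psi)\le\int_{c-p}^{c-a}\zeta+\int_0^{c-p}\zeta\le\kappa(c-a).$$
So $f(c)\le f(a)$, a contradiction.

It follows that $f'\ge0$ at every record where $f'$ exists. Hence $f'=0$ at all records outside a null set. Since $f$ is Lipschitz, it maps the set of records to a null set.

On the other hand, if $0<y<f(L)$, then the first $c\in Q_0$ with $f(c)\ge y$ is a record. It satisfies $f(c)=y$, because it is a limit from the left of points of $Q$. So the image of the records contains $(0,f(L))$. Therefore $f(L)\le0$. ∎

Put
$$w=h(0,1),\qquad m=A(1/2),\qquad\mathsf D=\max_{0\le c\le1}\big(w-h(0,c)-\tfrac32(1-c)\big)\ge0 .$$
We have $w=M(1/2)+\alpha/2$ and $d_*\le\frac12-m$. So Proposition 3.1 gives
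$$w\ge M(0)+3m+\tfrac{\alpha-1}2 .\tag{3.4}$$

**Proposition 3.3.** *Suppose that $0<\varepsilon<1/10$ and $H(\varepsilon,\frac12,1,\frac12)>H(0,\frac12,1,\frac12)$. Then, with $C$ absolute,*
$$w\ge4m-C\varepsilon,\tag{3.5}$$
$$w+\tfrac\alpha2\mathsf D\ge M(0)+(\alpha+2)m+\tfrac{\alpha-1}2-C\varepsilon .\tag{3.6}$$

*Proof.* The function $H(\cdot,\frac12,1,\frac12)$ has positive derivative on a subset of $(0,\varepsilon)$ of positive measure. For a typical $a_0$ in this subset, (S) gives $H_a(a_0,c)>0$ for almost every $c\le1-\varepsilon$. By Lemma 2.3, each of $H_b,H_c,H_d$ is at least $s(d)$ on this line. Thus $\partial_ch=H_c+\frac12H_b+\frac12H_d\ge2s(d)$ there. Integrating gives (3.5).

For (3.6), let $d_0$ minimize $A(d)-d/\alpha$ on $[0,\frac12]$. Then $d_0\ge d_*$ and $\alpha A(d_0)\le d_0-d_*$. Proposition 3.1 gives
$$M_1:=M(d_0)+\alpha d_0\ \ge\ M(0)+(\alpha+2)A(d_0)+(\alpha-1)d_0 .\tag{3.7}$$
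If $d_0\ge\frac12-\varepsilon$, this already implies (3.6).

Otherwise apply Lemma 2.4 with this $d_0$, and choose a typical $a_0$ as above. Translate the coordinates $(a,c)$ so that $(a_0,a_0+2d_0)$ is the origin. We work in the triangle $0\le a\le c\le L$, where $L=1-\varepsilon-a_0-2d_0>0$.

Put $\sigma(u)=s(d_0+u/2)$ and $S(u)=\int_0^u\sigma$. By the choice of $d_0$ and the definition of $M$,
$$S(u)\ge u/\alpha,\qquad h(u,u)\ge M_1+\alpha u .$$
On the side $a=0$ we have $H_a>0$. Hence $g\ge\sigma(c)$ and $H_b\ge\sigma(c)$ there.

Put $\psi(c)=1-g(0,c)$. If $\psi=0$ almost everywhere, let $c_1=0$. Otherwise choose a typical $c_1$ such that $\psi(c_1)>0$ and $\psi=0$ almost everywhere on $(c_1+\varepsilon,L)$. By property 3, $g<1$ on the line $c=c_1$. Hence $H_a$ and $H_b$ are at most $1-\sigma(c_1-a)$ there. Put
$$\phi(a)=H_a(a,c_1),\qquad X=\int_0^{c_1}\phi .$$

Integrate property 2 from $(c_1,c_1)$ to $(0,c_1)$ and then to $(0,L)$. Property 1 contributes a further $S(L)/2$. We obtain
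$$h(0,L)\ge M_1+S(L)+(\alpha-\tfrac12)c_1+(L-c_1)-X-\varepsilon .\tag{3.8}$$

Next we apply Lemma 3.2 on $[0,c_1]$, with $\zeta=1-\sigma$ and $\kappa=1-1/\alpha$. Its first two hypotheses were checked above. For the third, let $a<c<c_1$ with $\phi(a),\psi(c)>0$. Property 3 gives $H_a(a,c)\ge\phi(a)$ and $g(a,c)\le1-\psi(c)$. By property 4, either $\sigma(c-a)=0$ or $1-\psi(c)\ge\phi(a)+\sigma(c-a)$. This is the third hypothesis.

The lemma yields
$$X\le\frac{c_1}2,\qquad\int_0^{c_1}g(0,c)\,dc\ge X+\frac{c_1}\alpha .$$
Integrating along the whole side $a=0$, and using property 1 again, we get
$$\mathsf D+\tfrac32L+C\varepsilon\ \ge\ h(0,L)-h(0,0)\ \ge\ S(L)+X+\frac{c_1}\alpha+(L-c_1)-\varepsilon .\tag{3.9}$$

Add $\alpha/2$ times (3.9) to (3.8). Since $h(0,L)=w+O(\varepsilon)$,
$$\begin{aligned}
w+\tfrac\alpha2\mathsf D+C\varepsilon&\ge M_1+\tfrac{\alpha+2}2S(L)+\tfrac\alpha4c_1-(1-\tfrac\alpha2)X+(1-\tfrac\alpha4)(L-c_1)\\
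&\ge M_1+\tfrac{\alpha+2}2S(L)+\tfrac{\alpha-1}2L .
\end{aligned}$$
The last step uses $X\le c_1/2$ and $\alpha\le2$. Finally, $S(L)=2(m-A(d_0))+O(\varepsilon)$ and $L=1-2d_0+O(\varepsilon)$. So (3.7) gives (3.6). ∎

## 4. Proof of Theorem E

We use two elementary facts.

**(F1)** Fix $x$, $\theta_0$, $|t|\lesssim R$ and $K\ge1$. The planks with $|e_\theta-e_{\theta_0}|\lesssim\sigma$ and $x+te_\theta-y\in K\Pi_\theta(\sigma^2R,\sigma R)$ lie in $O(K^2)$ $\sigma$-envelopes. Indeed, these rectangles $\Pi_\theta$ are all comparable, and $t(e_\theta-e_{\theta_0})$ lies in a bounded dilate of each.

**(F2)** Suppose that all conditional probabilities of $Z$ given $Z'$ are at most $R^{-\kappa}$. After conditioning on an event of probability $R^{-o(1)}$, we still have $\mathbf H(Z|Z')\ge\kappa-o(1)$. This follows from the chain rule for relative entropy.

Suppose that one part of the theorem fails along a sequence with $R\to\infty$ and $\eta\to0$. Choose a pair $(z,T)$ with $z\in Y(T)$ at random, with law proportional to $\omega\times$ counting measure.

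Let $n(z)=\#\{T:z\in Y(T)\}$. Then $n(z)\ge\mu/2$ with probability at least $1/2$. So there is $\mu'\ge\mu/4$ for which the event $\mu'\le n(z)<2\mu'$ has probability $R^{-o(1)}$. Condition on this event, and apply Lemma 2.1 to $(z/R,\theta)$, where $\theta$ is the angle of $T$. Let $H$ be the resulting profile.

The components of $x+te_\theta$ along $e_\theta$ and $e_\theta^\perp$ are $Q_z(\theta)$ and $Q_z'(\theta)$. So $T$ and $Z_{(0,1/2,1,1/2)}$ determine each other up to $R^{o(1)}$ values. Up to errors $o(1)$, we obtain the following.

- $w\le\log\#W$.
- $m\ge\mathbf H(T|z)\ge\log\mu'$. Here we use (F2), and the fact that $(z,\theta_{1/2})$ determines $T$ up to $R^{o(1)}$ values.
- $\mathsf D\le\log D$. Indeed, by (F1), the value of $Z_{(0,d,2d,d)}$ confines $T$ to $R^{o(1)}$ envelopes with $\sigma=R^{-d}$.
- Under the ball condition, $M(0)\ge\log(I/\mu')-\alpha$. Indeed, each atom of $Z_{(b,b,b,0)}$ has probability at most $R^{\alpha(1-b)+o(1)}\mu'/I$.
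- Under the two-ends condition, $H(\varepsilon,\frac12,1,\frac12)-H(0,\frac12,1,\frac12)\ge\varepsilon^2$. This follows from (F2), because $Z_{(\varepsilon,1/2,1,1/2)}$ determines the grid cube containing $z$ up to $O(1)$ values.

Substituting these into (3.4), (3.5) and (3.6) gives (a), (b) and (c), respectively, for all large $R$ in the subsequence. This is a contradiction. ∎

## 5. Estimates at a single frequency

Fix $\chi\in C_c^\infty(\{\frac12<|\xi|<2\})$, and define $P_R$ by $\widehat{P_Rf}=\chi(\cdot/R)\hat f$.

For $N\ge1$, say that a measure $\omega$ on $\mathbb R^3$ has *type $(\alpha,N)$* if
$$\omega(B(z,r))\le Nr^\alpha,\qquad\omega\big(B(z,r)\cap\{|t-\phi(x)|\le1\}\big)\le r^\alpha$$
for all $z$, all $r\ge1$ and all $1$-Lipschitz functions $\phi$. Type $(\alpha,1)$ is the ball condition. The type is preserved under translation and restriction, and it implies $\omega(B_R)\lesssim R^3$.

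**Proposition 5.1.** *Let $u=e^{it\sqrt{-\Delta}}P_1f$. Let $\omega$ have type $(\alpha,N)$ and be supported in $\{|x|\le R,\ R\le t\le2R\}$. Then $\int|u|^p\,d\omega\lessapprox K\|f\|_p^p$ in each of the following cases.*

| Case | Range | $p$ | $K$ |
|---|---|---|---|
| (i) | $1\le\alpha\le2$, $N=1$ | $\alpha+2$ | $R^{\alpha/2}$ |
| (ii) | $0<\alpha\le1$ | $2\alpha+1$ | $N^\alpha R^{\alpha-1/2}$ |
| (iii) | $1<\alpha\le2$ | $\alpha$ | $N^{\alpha-1}R^{\alpha/2}$ |

*In case (i), and in case (ii) with $\alpha\ge\frac12$, it is enough that $\omega$ be supported in $B_{CR}$.*

Since $|u|\lesssim R^C\|f\|_p$ and $\|\omega\|\lesssim R^3$, it suffices to prove the corresponding weak-type bounds.

### 5.1. Case (i), and case (ii) with $\alpha\ge1/2$

Here $p\ge2$ and $K=N^\alpha R^{p/2-1}$. Put
$$Eg(x,t)=\int e^{i(x\cdot\xi+t|\xi|)}\chi(\xi)g(\xi)\,d\xi .$$
Take a smooth function $0\le\tilde\chi\le1$ supported in $\{\frac13<|\xi|<3\}$ and equal to $1$ on $\operatorname{supp}\chi$. Take a smooth angular partition $\sum_\theta\psi_\theta^2=1$ adapted to the plank angles. For $T=(\theta,y)$, define
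$$\varphi_T(\xi)=(2\pi)^{-1}R^{1/4}\,\tilde\chi(\xi)\psi_\theta(\xi)\,e^{-iy\cdot\xi}.$$
Fourier series on $2\pi\times2\pi R^{-1/2}$ rectangles give
$$Eg=\sum_T\langle g,\varphi_T\rangle E\varphi_T,\qquad\sum_T|\langle g,\varphi_T\rangle|^2\le\|g\|_2^2,\qquad\Big\|\sum_Ta_T\varphi_T\Big\|_2\le\|a\|_{\ell^2}.\tag{5.1}$$
For $|t|\lesssim R$ and every $n$, integration by parts gives
$$|E\varphi_T(x,t)|\lesssim_nR^{-1/4}\big(1+|v\cdot e_\theta|+R^{-1/2}|v\cdot e_\theta^\perp|\big)^{-n},\qquad v=x+te_\theta-y .\tag{5.2}$$

For $a\in\ell^2$, define
$$\Lambda(a)=\sup_{\sigma,U}\ \frac1{\sigma^3R}\sum_{T\in U}|a_T|^2,$$
where $U$ ranges over $\sigma$-envelopes. Deleting coefficients does not increase $\Lambda$. It is also nearly preserved under a change of scale.

**Lemma 5.2.** *Let $1\le\rho\le R$, $|t_0|\lesssim R$ and $\eta>0$. There are coefficients $a'$ at scale $\rho$ such that*
$$\sum_Ta_TE\varphi_T(x_0+x,t_0+t)=\sum_{T'}a'_{T'}E\varphi_{T'}(x,t),\qquad\|a'\|_2\le\|a\|_2,\qquad\Lambda(a')\lesssim_\eta R^{2\eta}\Lambda(a).$$

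*Proof.* Put $a'_{T'}=\sum_Ta_T\langle e^{i(x_0\cdot\xi+t_0|\xi|)}\varphi_T,\varphi_{T'}\rangle$. The first two assertions follow from (5.1).

Let $T=(\theta,y)$ and $T'=(\theta',y')$. The inner product vanishes unless $|e_\theta-e_{\theta'}|\lesssim\rho^{-1/2}$. It has the rapid decay in (5.2), with $v=x_0+y'+t_0e_\theta-y$.

Let $T'$ range over a $\sigma$-envelope $U'$ at scale $\rho$, centred at $(\theta_0,y_0)$. Put $\sigma_1=\sigma(\rho/R)^{1/2}\ge R^{-1/2}$. Up to an error $O(R^{-100}\Lambda(a))$ in $\sum_{U'}|a'_{T'}|^2$, only the planks with
$$|e_\theta-e_{\theta_0}|\lesssim\sigma,\qquad x_0+y_0+t_0e_\theta-y\in CR^\eta\,\Pi_\theta(\sigma_1^2R,\sigma_1R)$$
contribute. By (F1), they lie in $O(R^{2\eta}\sigma/\sigma_1)$ $\sigma_1$-envelopes. So (5.1) gives
$$\sum_{T'\in U'}|a'_{T'}|^2\lesssim R^{2\eta}\frac\sigma{\sigma_1}\,\sigma_1^3R\,\Lambda(a)=R^{2\eta}\sigma^3\rho\,\Lambda(a).\qquad∎$$

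**Lemma 5.3.** *In the cases under consideration, for every $\lambda>0$,*
$$\lambda^p\,\omega\Big\{z\in B_R:\Big|\sum_Ta_TE\varphi_T(z)\Big|\ge\lambda\Big\}\lessapprox N^\alpha\Lambda(a)^{p/2-1}\|a\|_2^2 .$$

*Proof.* Let $\mathcal C(R)$ be the best constant. By homogeneity take $\lambda=1$. Let $X_0$ be the set on the left, and assume $\omega(X_0)>0$.

We have $\sum_T|E\varphi_T|\lesssim R^{1/4}$, $|a_T|^2\le R^{-1/2}\Lambda(a)$ and $|Eg|\lesssim\|g\|_2$. So $\Lambda(a)\gtrsim1$ and $\|a\|_2\gtrsim1$. It follows that $\mathcal C(R)\lesssim R^3$, and that we may assume $\|a\|_2^2\le R^3$.

Fix $\varepsilon$, and take $\eta\le\varepsilon^2$ as in Theorem E. Coefficients below $R^{-1}$ are negligible, as are the tails of the packets outside $T^\eta$. By pigeonholing, there are a number $\tau$, a set $W$ of at most $R^3$ planks with $\tau\le|a_T|<2\tau$, and a set $X\subset X_0$ such that
$$\omega(X)\gtrsim\frac{\omega(X_0)}{\ln R},\qquad\Big|\sum_{T\in W}a_TE\varphi_T\Big|\ge\lambda_1:=\frac c{\ln R}\quad\text{on }X .$$

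For each $T\in W$, start with $Y(T)=X\cap T^\eta$. While some grid cube $B$ violates the two-ends condition, remove $B$ from $Y(T)$ and write $T\sim B$. Allow at most $\lceil R^{2\varepsilon^2}\rceil$ removals. If this limit is reached, the remainder has measure at most $e^{-R^{\varepsilon^2}}\omega(X)$; discard it and set $Y(T)=\emptyset$. The final sets satisfy the two-ends condition, and the discarded remainders have total measure at most $\omega(X)/3$.

At every point $z\in X\cap B$ outside those remainders, one of the following holds:

1. $\big|\sum_{T\sim B}a_TE\varphi_T(z)\big|\ge\lambda_1/3$;
2. $z$ lies in at least $c\lambda_1R^{1/4}/\tau$ of the sets $Y(T)$.

So one of these alternatives holds on a third of $X$.

In the first case, apply Lemma 5.2 at the centre of each cube, with $\rho=R^{1-\varepsilon}$, and sum over the cubes. Each plank is used $O(R^{2\varepsilon^2})$ times. Hence
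$$\omega(X_0)\lesssim_\varepsilon R^{C\varepsilon^2}\,\mathcal C(R^{1-\varepsilon})\,N^\alpha\Lambda(a)^{p/2-1}\|a\|_2^2 .$$

In the second case, apply Theorem E to $\omega|_X$. We have
$$\mu\gtrsim\max(1,\lambda_1R^{1/4}/\tau),\qquad1\le D\le\Lambda(a)R^{-1/2}\tau^{-2}.$$
We claim that
$$k\mu^{p-1}\lesssim R^{C\varepsilon}N^\alpha D^{p/2-1}R^{(p-1)/2}.\tag{5.3}$$
In case (i), this is Theorem E(c).

In case (ii), Theorem E(b) gives $k=\mu\,\omega(X)/\#W\lesssim R^{C\varepsilon}NR^\alpha\mu^{-2}$. Also $k\lesssim R^{\alpha+\eta}$, since $T^\eta$ lies within $R^\eta$ of a $1$-Lipschitz graph. The geometric mean of these bounds with weights $\alpha$ and $1-\alpha$ gives (5.3).

Insert the bounds for $\mu$ and $D$ into (5.3). The powers of $R$ cancel, and we get
$$\omega(X)=\frac{k\,\#W}\mu\lesssim_\varepsilon R^{C\varepsilon}N^\alpha\Lambda(a)^{p/2-1}\tau^2\,\#W\le R^{C\varepsilon}N^\alpha\Lambda(a)^{p/2-1}\|a\|_2^2 .$$

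We have shown that $\mathcal C(R)\lesssim_\varepsilon R^{C\varepsilon^2}\mathcal C(R^{1-\varepsilon})+R^{C\varepsilon}$. The number $\kappa=\limsup\ln\mathcal C(R)/\ln R$ is at most $3$ and satisfies
$$\kappa\le\max\{(1-\varepsilon)\kappa+C\varepsilon^2,\ C\varepsilon\}.$$
So $\kappa\le C\varepsilon$ for every $\varepsilon$, which proves the lemma. ∎

Now take $a_T=\langle\hat f,\varphi_T\rangle$. For $T$ in a fixed $\sigma$-envelope, the functions $\check\varphi_T$ are negligible outside one rectangle of area $O(R^{2\eta}\sigma^3R^2)$. So (5.1) gives $\Lambda(a)\lessapprox R\|f\|_\infty^2$, and therefore
$$\lambda^p\,\omega\{|u|\ge\lambda\}\lessapprox K\|f\|_\infty^{p-2}\|f\|_2^2 .$$

Normalize $\|f\|_p=1$. After applying the multiplier $\tilde\chi$, we may assume $\|f\|_\infty\lesssim1$. The part of $f$ where $|f|\le R^{-10}$ is negligible. Apply the last inequality to each of the other $O(\ln R)$ dyadic level sets of $f$. This proves Proposition 5.1 in these cases.

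### 5.2. Case (ii) with $\alpha<1/2$, and case (iii)

Now $p'\ge2$. For $t\sim R$ we have the standard kernel bound
$$|u(x,t)|\lesssim_nR^{-1/2}\int|f(y)|\,\big(1+\big||x-y|-t\big|\big)^{-n}\,dy .\tag{5.4}$$
For $z=(x,t)$, put $C_z=\{y:||x-y|-t|\le1\}$, and let $\Psi(y)=\omega\{z:y\in C_z\}$. It suffices to prove
$$\int\Psi^{p'}\lessapprox N^{1/2}R\,\|\omega\|\quad\text{in case (ii)},\qquad\int\Psi^{p'}\lessapprox NR^{p'}\|\omega\|\quad\text{in case (iii)},\tag{5.5}$$
for measures of type $(\alpha,N)$ supported in a ball of radius $cR$ on which $t\sim R$. Indeed, restrict $\omega$ to $\{|u|\ge\lambda\}$, integrate (5.4), and use Hölder's inequality. The tails in (5.4) are handled by translating $\omega$ in $t$.

For a pair $z,z'$, put $\ell=1+|z-z'|$ and $\Delta=1+\big||x-x'|-|t-t'|\big|$. The standard estimate for two annuli [W2] is
$$|C_z\cap C_{z'}|\lesssim R(\ell\Delta)^{-1/2}.$$
Set $\varrho=\ell^\alpha$ in case (ii), and $\varrho=R(\ell\Delta)^{(\alpha-1)/2}$ in case (iii). We claim that, for $y\in C_z$,
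$$\omega\{z':\ y\in C_{z'},\ \varrho(z,z')\le r\}\lesssim r .$$

All these $z'$ lie within $1$ of the graph $t'=|x'-y|$. This proves the claim in case (ii). In case (iii), the law of cosines shows that the angle between $x-y$ and $x'-y$ is $O(\sqrt{\ell\Delta}/R)$. So the points with $\sqrt{\ell\Delta}\le v$ are covered by $O(R/v)$ balls of radius $v$. They have mass $O(Rv^{\alpha-1})$, as claimed.

Thus $\varrho(z,z')\gtrsim\Psi(y)$ for at least half of the mass counted by $\Psi(y)$. Since $p'\ge2$, we obtain
$$\int\Psi^{p'}\lesssim R\iint\varrho^{\,p'-2}(\ell\Delta)^{-1/2}\,d\omega(z)\,d\omega(z').\tag{5.6}$$

In case (ii), the integrand is $\ell^{-\alpha}\Delta^{-1/2}$. For fixed $z$, the set where $\ell\le\ell_0$ and $\Delta\le\Delta_0$ has mass
$$\lesssim\ell_0^\alpha\min(N,\Delta_0)\le\ell_0^\alpha(N\Delta_0)^{1/2}.$$
Dyadic summation gives (5.5).

In case (iii), the right side of (5.6) is $R^{p'-1}\iint(\ell\Delta)^{(1-\alpha)/2}\,d\omega\,d\omega$. So it suffices to show, for $1\le\Delta_0\le\ell_0\lesssim R$, that
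$$(\omega\times\omega)\{\ell\le\ell_0,\ \Delta\le\Delta_0\}\lessapprox N\Delta_0^\alpha(\ell_0/\Delta_0)^{(\alpha+1)/2}\|\omega\| .$$
Localize to balls of radius $C\ell_0$, shrink by the factor $\Delta_0$, and divide the measure by $N\Delta_0^\alpha$. We obtain a measure $\omega$ on $B_\rho$, with $\rho\sim\ell_0/\Delta_0$, that satisfies the ball condition. We may assume that $\rho$ is large. Each pair being counted then lies in a common set $T^\eta$ at scale $\rho$. So it is enough to prove
$$\sum_T\omega(T^\eta)^2\lesssim_\varepsilon\rho^{(\alpha+1)/2+C\varepsilon}\|\omega\| .$$

The planks of mass at most $1$ contribute $O(\rho^{1/2+2\eta}\|\omega\|)$. Divide the others into $O(\ln\rho)$ classes of comparable mass, and take $Y(T)=T^\eta$. Each class contributes about $k\mu\|\omega\|$. If $\mu\ge1$, apply Theorem E(a). If $\mu<1$, cover $T^\eta$ by balls of radius $\rho^{1/2}$ to get $k\lesssim\rho^{(\alpha+1)/2+C\eta}$. This completes the proof of Proposition 5.1. ∎

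## 6. Proofs of the main results

**Proof of Theorem A.** By Littlewood–Paley summation, it suffices to show that
$$\|e^{it\sqrt{-\Delta}}P_Rf\|_{L^q(\nu)}\lessapprox R^{\gamma_\alpha(p,q)}\|f\|_p .\tag{6.1}$$
The kernel decays rapidly for $|x|\ge3$, and $p\le q$. So we may assume that $\nu$ is supported in $|x|\le1$.

The kernel bound (5.4) gives (6.1) for $(p,q)=(\infty,\infty)$, $(1,\infty)$ and $(1,1)$. Apply Proposition 5.1 to $\omega=R^\alpha\nu(\cdot/R)$, with $N=1$. This gives (6.1) for $p=q\in\{\alpha,\alpha+2\}$ if $\alpha>1$, and for $p=q=2\alpha+1$ if $\alpha\le1$.

In the $(1/p,1/q)$ plane, join these diagonal points to $(1,0)$. This divides the region $p\le q$ into triangles, and $\gamma_\alpha$ is affine on each. Interpolation proves (6.1).

Sharpness follows from three standard examples at frequency $R$, one for each term of $\gamma_\alpha$.

1. A focusing wave has $\|f\|_p\lesssim R^{-1/2-1/p}$ and size $\gtrsim1$ on a ball of radius $c/R$. Give this ball mass $cR^{-\alpha}$.
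2. A single wave packet has $\|f\|_p\lesssim R^{-3/(2p)}$ and size $\gtrsim1$ on a space-time rectangle with sides about $1$ and $R^{-1/2}$. Spread mass $cR^{-(\alpha-1)_+/2}$ uniformly over this rectangle.
3. If $\hat f=R^{-2}\chi(\cdot/R)$ with $\chi\ge0$ radial, then $\|f\|_p\lesssim R^{-2/p}$, and the wave has size $\gtrsim R^{-1/2}$ on $|x|=t$. Use a small multiple of surface measure on this cone. ∎

**Proof of Corollary B.** By the asymptotics of the Bessel function $J_0$, the operator $\mathcal AP_R$ is, up to a negligible error, a finite sum of terms
$$(Rt)^{-1/2-j}e^{\pm it\sqrt{-\Delta}}P_R^{(j,\pm)},\qquad j\ge0,$$
where each $P_R^{(j,\pm)}$ has the same form as $P_R$. So its norm from $L^p$ to $L^q(\nu)$ is $\lessapprox R^{\gamma_\alpha(p,q)-1/2}$.

The push-forward of an $\alpha$-dimensional measure on $\mathbb R^2$ under a measurable map $x\mapsto(x,t(x))$ is $\alpha$-dimensional. Linearizing the supremum therefore gives, for $\alpha$-dimensional $\nu$ on $\mathbb R^2$ and all $p\le q$,
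$$\big\|\sup_{1\le t\le2}|\mathcal AP_Rf|\big\|_{L^q(\nu)}\lessapprox R^{\gamma_\alpha(p,q)-1/2}\|f\|_p .\tag{6.2}$$
The hypotheses of the corollary imply $\gamma_\alpha(p,q)<1/2$, so both bounds can be summed over dyadic $R$. ∎

**Proof of Theorem C.** By Hölder's inequality we may assume $q\ge p$. We first show that
$$\|\mathcal AP_Rf\|_{L^q(\nu)L^s}\lessapprox\|f\|_p\qquad\text{whenever }\ \frac1s\ge\gamma_\alpha(p,q)-\frac12 .\tag{6.3}$$

If $\gamma_\alpha\le1/2$, this follows from (6.2). If $p=s=1$, it follows from polar coordinates. Recall that $\gamma_\alpha$ is affine on the triangles described above. By mixed-norm interpolation and Hölder's inequality in $t$, only one vertex remains:
$$p=q=2\alpha+1,\quad\frac ps=1-\alpha\quad\text{if }\alpha<1;\qquad\quad p=q=\alpha,\quad\frac ps=2-\alpha\quad\text{if }1<\alpha<2 .$$

Let $\|f\|_p=1$. For dyadic $\lambda\in[1,R^C]$, put
$$S_x=\{t\in[1,2]:\ \lambda\le|\mathcal AP_Rf(x,t)|<2\lambda\}.$$
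Sort the points $x$ with $|S_x|>0$ into classes $X_N$ on which $\max(1,R|S_x|)\sim N$, where $N$ is dyadic. Consider the measure
$$\bar\nu=\mathbf 1_{X_N}(x)\,\frac N{|S_x|}\,\mathbf 1_{S_x}(t)\,dt\,d\nu(x).$$
Then $cR^\alpha\bar\nu(\cdot/R)$ has type $(\alpha,N)$. Proposition 5.1(ii) or (iii) gives
$$\lambda^pN\nu(X_N)\lessapprox R^{2-\alpha-p/2}K .$$
In both cases this says $\lambda^p(N/R)^{p/s}\nu(X_N)\lessapprox1$. Summing over $\lambda$ and $N$ proves (6.3).

It remains to sum over $R$ when the inequality is strict. If $q=\infty$, the hypothesis says $s<p$, and polar coordinates give the theorem directly. If $s=\infty$, use (6.2). The case $p=1$ does not occur. By Hölder's inequality we may therefore assume $1<p\le q<\infty$ and $1<s<\infty$.

The measure $c\,\nu\times dt$ is $\min(2,1+\alpha)$-dimensional. So (6.1) gives a bound $O(R^{-c})$ for $\mathcal AP_R$ at $p=q=s=4$. Our point $(\frac1p,\frac1q,\frac1s)$ is a proper convex combination of $(\frac14,\frac14,\frac14)$ and a point covered by (6.3). Interpolation gives a negative power of $R$, which is summable. ∎

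**Proof of Corollary D.** For $p=q\ge2$, estimate (6.1) holds on every bounded time interval. For $p=2$ this follows by translating in time. For $p=\infty$ it is the kernel bound. At the critical exponent, if this exceeds $2$, it is the last assertion of Proposition 5.1. The other exponents follow by interpolation.

By finite speed of propagation, we may assume that the initial velocity $f$ lies in $L^p$. Linearize the suprema of $P_Ru$ and $\partial_tP_Ru$ over $0\le t\le t_1$. For every $\alpha$-dimensional $\nu$ on $\mathbb R^2$, this gives
$$\big\|\,\|P_Ru(x,\cdot)\|_{C^\beta[0,t_1]}\big\|_{L^p(\nu)}\lessapprox R^{\gamma_\alpha(p,p)-1+\beta}\|f\|_p .$$
These bounds are summable over dyadic $R$. Since $p>2$, Poisson's formula shows that the Littlewood–Paley series converges to $u$ everywhere. So the exceptional set, which is Borel, is null for every $\alpha$-dimensional measure. Frostman's lemma completes the proof. ∎
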